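\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\def\G{\Gamma}
\def\bG{\overline{\Gamma}}
\def\L{\Lambda}
\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\C{\mathcal{C}}
\def\M{\mathcal{M}}
\def\D{\mathcal{D}}
\def\e{\epsilon}
\def\k{\kappa}
\def\s{\sigma}
\def\one{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Analyticity of Manhattan Curves for Groups with Arbitrary Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Manhattan curve of two discrete faithful representations into isometry groups of real hyperbolic spaces is real analytic in the open positive quadrant whenever one of them is geometrically finite. No relation between their cusps is assumed, and the statement can fail if neither is geometrically finite. If both are, we find all singular points of the curve in the plane. We also prove that the Manhattan hypersurface of every relatively Anosov group is real analytic, improving the $C^1$ theorems of Kim--Oh--Zimmer and Reyes--Wang.
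\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the regularity of Manhattan curves in the presence of cusps. We show that their analyticity requires neither a symbolic coding nor any agreement between the cusps of the two representations.

We first fix notation. Let $\G$ be a group that is not virtually abelian, and let $\rho_i:\G\to\mathrm{Isom}(\H^{n_i})$, $i=1,2$, be discrete and faithful. Choose base points $o_i$, put $d_i(g)=d(o_i,\rho_i(g)o_i)$, and let $\delta_i$ be the critical exponent of $\rho_i(\G)$.

\begin{defn}
The \emph{Manhattan curve} $\C=\C(\rho_1,\rho_2)$ is the boundary of the convex set
\[
\Big\{(a,b)\in\R^2:\ \sum_{g\in\G}e^{-ad_1(g)-bd_2(g)}<\infty\Big\}.
\]
We say that $\rho_2$ \emph{opens a cusp} of $\rho_1$ if some element of $\G$ is parabolic for $\rho_1$ and loxodromic for $\rho_2$.
\end{defn}

The curve was introduced by Burger \cite{Bur}, who showed that it is $C^1$ for convex cocompact pairs. Sharp \cite{Sha} proved analyticity for closed surfaces. Cusps were first treated by Kao \cite{Kao1}, who proved analyticity for boundary-preserving isomorphic Fuchsian representations satisfying an extended Schottky condition. His theorem was extended to surfaces of finite area \cite{Kao2}, to quasi-Fuchsian groups \cite{BCK}, and to cusped Hitchin and cusped Anosov representations of geometrically finite Fuchsian groups \cite{BCKM}. These works use countable Markov shifts, and the two representations have the same parabolic elements. Further codings for groups with cusps were built by Li--Pan \cite{LP} in real hyperbolic space, and by Kim--Oh--Pan \cite{KOP} for certain higher rank representations of Fuchsian groups. Without cusps, analyticity is known for Anosov representations \cite{Qui2,Sam} and for strongly hyperbolic metrics on hyperbolic groups \cite{CT}. For general relatively Anosov groups, which include the type-preserving pairs of geometrically finite groups, the best result we know of is $C^1$ regularity. It was obtained independently by Kim--Oh--Zimmer \cite{KOZ} and Reyes--Wang \cite{RW}.

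Our first theorem puts no condition on $\rho_2$ beyond being discrete and faithful.

\begin{mainthm}\label{A}
Suppose that $\rho_1$ is geometrically finite.
\begin{enumerate}
\item If $\rho_2$ opens no cusp of $\rho_1$, then $\C$ is real analytic at each of its points with $a>0$.
\item If $\rho_2$ opens a cusp of $\rho_1$, then $\C$ is real analytic at each of its points with $a,b>0$. Moreover $\C\cap\{b\le0\}=[\delta_1,\infty)\times\{0\}$, and $\C$ is not analytic at $(\delta_1,0)$.
\item If $d_2-cd_1$ is bounded for some $c>0$, then $\C$ is a line. Otherwise $\C$ has nonzero curvature at the points in \textup{(1)}, and at the points with $a,b>0$ in \textup{(2)}.
\end{enumerate}
\end{mainthm}

Applying this in both orders settles the setting of \cite{Kao1} with the Schottky and boundary-preserving hypotheses removed.

\begin{maincor}\label{B}
Suppose that $\rho_1$ and $\rho_2$ are geometrically finite, for example that $\G$ is finitely generated and both are Fuchsian. Then $\C$ is real analytic except possibly at $(\delta_1,0)$ and $(0,\delta_2)$. The first point is singular exactly when $\rho_2$ opens a cusp of $\rho_1$, and the second exactly when $\rho_1$ opens a cusp of $\rho_2$. In the Fuchsian case, $\C$ has nonzero curvature throughout the open positive quadrant unless $\rho_1$ and $\rho_2$ are conjugate in $\mathrm{Isom}(\H^2)$.
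\end{maincor}

The hypothesis on $\rho_1$ cannot be dropped, nor weakened to finite generation.

\begin{mainthm}\label{Cx}
There is a pair of Fuchsian representations of an infinitely generated group whose Manhattan curve is not analytic in the open positive quadrant. For large $n$, there is also such a pair of discrete faithful representations of a finitely generated group in $\mathrm{Isom}(\H^n)$.
\end{mainthm}

We turn to higher rank. Let $G$ be a connected semisimple real algebraic group, $\mu$ its Cartan projection, and $\theta$ a nonempty symmetric set of simple roots. Let $\mathfrak a_\theta^*$ be the span of the fundamental weights $\omega_\alpha$, $\alpha\in\theta$. For $\G<G$ and $\phi\in\mathfrak a_\theta^*$, let $\delta^\phi(\G)$ be the critical exponent of $\sum_{g\in\G} e^{-s\phi(\mu(g))}$.

\begin{mainthm}\label{Dh}
Let $\G<G$ be a non-elementary relatively $\theta$-Anosov group. Then its Manhattan hypersurface $\{\phi\in\mathfrak a_\theta^*:\delta^\phi(\G)=1\}$ is real analytic. If $\G$ is Zariski dense, the second fundamental form is everywhere definite. In that case the $\theta$-growth indicator is real analytic on the interior of the $\theta$-limit cone, and its Hessian is negative definite transversally to the rays.
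\end{mainthm}

Theorems \ref{A} and \ref{Dh} come from one criterion, Theorem \ref{crit}, which covers proper actions on proper CAT($-1$) spaces and transverse groups. It gives analyticity at every point with a \emph{gap at infinity}. This condition is modelled on those of Dal'Bo--Otal--Peign\'e \cite{DOP}, Schapira--Tapie \cite{ST} and Wen (see \cite{KOZ}). To prove the criterion, we split a group element into an initial piece and a remainder in all reasonable ways at once, using a partition of unity. This yields a transfer operator on a compactification of $\G$ whose resolvent computes the Poincar\'e series exactly. Operators built from weighted contractions go back to Ruelle \cite{Rue}. The use of a small H\"older exponent against an exponential moment is borrowed from Le Page's work on random matrix products \cite{LeP}.

\begin{rem}
When $\rho_2$ is geometrically infinite, we do not describe the part of $\C$ with $a\le0$. We also do not decide whether Theorem \ref{Cx} has a finitely generated example in $\H^3$, and we make no formal comparison between our gap condition and Wen's.
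\end{rem}

Section \ref{s2} sets up the compactification, and Section \ref{s3} proves the criterion. Section \ref{s4} verifies the gap condition and proves the results above. One lemma of hyperbolic geometry is left to the appendix.

\section{Preliminaries}\label{s2}

\subsection{Length Functions}

In Sections \ref{s2} and \ref{s3}, $\G$ is a countable group carrying finitely many structures, each of one of the following two kinds.

\smallskip
(R) A proper non-elementary isometric action on a proper CAT($-1$) space with base point $o$. It contributes the function $g\mapsto\frac12d(o,go)$.

\smallskip
(H) An identification with a non-elementary \emph{$\theta$-transverse} subgroup of a group $G$ as above. This means that $\alpha(\mu(g))\to\infty$ on $\G$ for all $\alpha\in\theta$, and that distinct points of the infinite limit set $\L_\theta\subset G/P_\theta$ are transverse. For $\alpha\in\theta$ we use a Tits representation $\Phi_\alpha:G\to\mathrm{SL}(V_\alpha)$ with a suitable Euclidean norm. It has the following standard properties \cite{GGKW}.
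\begin{itemize}
\item $\log\|\Phi_\alpha(g)\|$ is a fixed positive multiple of $\omega_\alpha(\mu(g))$, and the ratio of the first two singular values is $e^{\alpha(\mu(g))}$.
\item Each flag determines a line and a hyperplane in $V_\alpha$. The line of a flag is not contained in the hyperplane of a transverse flag.
\item If $g_n^{\pm1}\to\xi^\pm\in\L_\theta$, every limit of $\Phi_\alpha(g_n)/\|\Phi_\alpha(g_n)\|$ has the line of $\xi^+$ as image and the hyperplane of $\xi^-$ as kernel.
\end{itemize}
This structure contributes the functions $\log\|\Phi_\alpha(\cdot)\|$, $\alpha\in\theta$.

\smallskip
Let $\k=(\k_1,\dots,\k_m)$ list all the functions contributed. Put
\[
|g|=\sum_i\k_i(g),\qquad u_i(g,x)=e^{\k_i(gx)-\k_i(g)-\k_i(x)},\qquad u=\min_iu_i .
\]
Each $\k_i$ is nonnegative and subadditive, and tends to infinity on $\G$. There is $A$ with $2(|g|+|g^{-1}|)\le A|g|$ for all $g$. Subadditivity gives $e^{-\frac A2\min(|g|,|x|)}\le u(g,x)\le u_i(g,x)\le1$, and the definition gives
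\begin{equation}\label{coc}
u_i(h,kx)\,u_i(k,x)=u_i(hk,x)\,u_i(h,k).
\end{equation}
In case (R), $u_i(g,x)=e^{-(g^{-1}o|xo)_o}$, where $(\cdot|\cdot)_o$ is the Gromov product. Hence both kinds of structure have the following property.

\smallskip
(T) \emph{If $g_n^{-1}$ and $x_n$ converge to distinct points of the limit set of a structure, then its functions $u_i(g_n,x_n)$ are bounded away from zero.}

\begin{prop}\label{metric}
There are a totally bounded metric $\varrho\le1$ on $\G$ in which all points are isolated, a function $\eta:\G\to(0,1]$ tending to $0$, a finite set $F\subset\G$ and $c\in(0,1]$ such that, for all $g,x,y\in\G$:
\begin{enumerate}
\item[(P1)] $|u_i(g,x)-u_i(g,y)|\le\varrho(x,y)$ for all $i$;
\item[(P2)] $\varrho(gx,gy)\le\dfrac{\eta(g)}{u(g,x)u(g,y)}\varrho(x,y)$;
\item[(P3)] $u(g,fx)\ge c$ for some $f\in F$.
\end{enumerate}
\end{prop}

\begin{proof}
We define $\varrho_i$ and $\eta_i$ for each $i$. Then $\eta=\max\eta_i$, and $\varrho=\max\varrho_i$ off the diagonal.

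In case (R), put $\varrho_i(x,y)=e^{-(xo|yo)_o}$ and $\eta_i(g)=e^{-d(o,go)}$. The function $\varrho_i$ satisfies the triangle inequality, because CAT($-1$) spaces are strongly hyperbolic \cite{NS}. This gives (P1), and (P2) for $\varrho_i,\eta_i,u_i$ is an identity. Total boundedness follows from properness of the space.

In case (H), write $\hat x=\Phi_\alpha(x)/\|\Phi_\alpha(x)\|$ and put
\[
\varrho_i(x,y)=\max_{|v|=|w|=1}|\hat xv\wedge\hat yw|,\qquad\eta_i(g)=e^{-\alpha(\mu(g))}.
\]
The triangle inequality follows from $|p\wedge p'|\le|p\wedge q|+|q\wedge p'|$, valid for $|p|,|p'|\le1=|q|$. Choose a unit vector $w$ such that $q=\hat yw$ is a unit vector. For $|v|=1$ we have $\hat xv=\lambda q+p$ with $|\lambda|\le1$ and $|p|\le\varrho_i(x,y)$. So $\|\hat g\hat x\|\le\|\hat g\hat y\|+\varrho_i(x,y)$, which is (P1). Next, (P2) follows from $\|\wedge^2\hat g\|=\eta_i(g)$. Any sequence of distinct elements has a subsequence along which $\hat x_n$ tends to a rank one matrix, and this subsequence is Cauchy.

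In both cases $2\varrho_i(x,y)\ge\varrho_i(x,x)>0$, so points are isolated.

If (P3) fails for all $F$ and $c$, there are $g_n,x_n$ with $u(g_n,fx_n)\to0$ for every $f\in\G$. Both sequences leave every finite set. We may assume that, in the $j$th structure, $g_n^{-1}\to\xi_j^-$ and $x_n\to\xi_j^+$. By (T), each $f\in\G$ satisfies $f\xi_j^+=\xi_j^-$ for some $j$. So finitely many cosets of stabilizers of limit points cover $\G$. These stabilizers have infinite index, which contradicts Neumann's lemma \cite{Neu}.
\end{proof}

Let $\bG=\G\sqcup\L$ be the completion of $(\G,\varrho)$. It is compact and $\L$ is closed. For a single structure, $\L$ is the usual limit set. By (P2), $g$ and $g^{-1}$ act on $\bG$ with Lipschitz constant at most $e^{A|g|}$. The functions $u_i(g,\cdot)$, the identity \eqref{coc} and (P1)--(P3) extend to $x,y\in\bG$. So does the cocycle
\[
\beta(g,x)=\k(gx)-\k(x)=\k(g)+(\log u_i(g,x))_{i}.
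\]
Since $u(g,e)=1$, (P2) gives
\begin{equation}\label{near}
\varrho(gx,g)\le\eta(g)/u(g,x).
\end{equation}

\subsection{The Manhattan Hypersurface}

For $T\subset\G$ and $t\in\R^m$ put $Q_T(t)=\sum_{g\in T}e^{-\ip t{\k(g)}}$, and let $Q=Q_\G$. The set $\D=\{Q<\infty\}$ is convex and is stable under adding vectors with nonnegative entries. The \emph{Manhattan hypersurface} is $\M=\partial\D$. Let $\one=(1,\dots,1)$. Then $t\in\M$ exactly when $s\mapsto Q(t+s\one)$ has abscissa of convergence $0$. If $\M$ is nonempty, it is the graph of a convex function over $\one^\perp$. For $t\in\D$, let $m_t$ be the measure giving mass $e^{-\ip t{\k(g)}}$ to each $g\in\G$.

\begin{defn}
For $\e>0$ and finite $B\subset\G$, let $I(\e,B)$ be the set of $y\in\G$ that \emph{cannot} be written $y=gx$ with $g,x\notin B$ and $u(g,x)\ge\e$. A point $t_0\in\M$ has a \emph{gap at infinity} if there is $\e>0$ such that, for every finite $B$, the series $Q_{I(\e,B)}$ converges in a neighborhood of $t_0$.
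\end{defn}

We will need a version of Sullivan's shadow lemma \cite{Sul}. Put $O_g=\{gx:x\in\bG,\ u(g,x)\ge c\}$.

\begin{lem}\label{shadow}
For $t\in\M$ there are a probability measure $\nu$ on $\bG$ and $C>0$ such that, for all $g\in\G$ and Borel sets $E$,
\[
\nu(gE)=\int_Ee^{-\ip t{\beta(g,x)}}\,d\nu(x),\qquad \nu(O_g)\ge C^{-1}e^{-\ip t{\k(g)}}.
\]
\end{lem}

\begin{proof}
Take a weak limit of $m_{t+s\one}/Q(t+s\one)$ as $s\downarrow0$. The first formula passes to the limit because $\beta(g,\cdot)$ is continuous. By (P3), the sets $f^{-1}g^{-1}O_g$, $f\in F$, cover $\bG$. So $\nu(g^{-1}O_g)$ is bounded below. On $g^{-1}O_g$ the difference $\beta(g,\cdot)-\k(g)$ is uniformly bounded.
\end{proof}

\subsection{Spectral Tools}

For $0<\gamma\le1$, let $C^\gamma$ be the space of complex $\gamma$-H\"older functions on $\bG$, with norm $\|f\|=\|f\|_\infty+[f]_\gamma$. Its unit ball is precompact for $\|\cdot\|_\infty$. Hennion's theorem \cite{Hen} therefore applies: if a bounded operator satisfies $\|L^nf\|\le r_n\|f\|+R_n\|f\|_\infty$ for all $n$, then its essential spectral radius is at most $\liminf r_n^{1/n}$.

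We also use two facts of perturbation theory \cite{Kat}. An isolated part of the spectrum persists under small perturbations. In a holomorphic family, an algebraically simple isolated eigenvalue and its eigenvector vary holomorphically.

\section{Transfer Operators without a Coding}\label{s3}

\begin{thm}\label{crit}
If $t_0\in\M$ has a gap at infinity, then $\M$ is a real analytic hypersurface near $t_0$. The kernel of its second fundamental form at $t_0$ is
\[
V_0=\{v\in\R^m:\ \ip v{\k(\cdot)}\text{ is bounded on }\G\}.
\]
\end{thm}

The proof occupies this section.

\subsection{A Partition of Unity}

Decreasing $\e$ shrinks $I(\e,B)$. So we may assume that the constant $\e$ of the gap satisfies $\e\le c\,u(f,x)$ for all $f\in F$ and $x\in\bG$. Choose a finite set $B\ni e$ such that every $g\in\G\setminus B$ satisfies
\[
\eta(g)\le\e^3/64,\qquad\min_i\k_i(g)\ge1+\log(4/\e),\qquad\varrho(g,\L)\le\e/8 .
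\]
If $g\notin B$ and $u(g,x)\ge\e/4$, then (P1) and (P2) give
\begin{equation}\label{contr}
\min_i\beta_i(g,x)\ge1,\qquad\varrho(gx,gx')\le\tfrac12\varrho(x,x')\ \text{ whenever }\varrho(x,x')\le\e/8 .
\end{equation}
Put $S=I(\e,B)\setminus B$.

\begin{lem}\label{cover}
Every $y\in\G\setminus B$ can be written $y=gx$ with $g\in S$ and $u(g,x)\ge\e/2$.
\end{lem}

\begin{proof}
Among the factorizations $y=gx$ with $g\notin B$ and $u(g,x)\ge\e/2$, choose one with $|g|$ minimal. There is at least one, namely $y=ye$. Suppose $g\notin S$. Then $g=hk$ with $h,k\notin B$ and $u(h,k)\ge\e$. By \eqref{coc}, $u(k,x)\ge\e^2/2$, so \eqref{near} gives $\varrho(kx,k)\le\e/2$. Hence $u(h,kx)\ge\e/2$ by (P1). Also $\k_i(g)\ge\k_i(h)+\k_i(k)+\log\e>\k_i(h)$ for all $i$. The factorization $y=h(kx)$ contradicts minimality.
\end{proof}

\begin{lem}\label{pou}
There are functions $\chi_g:\bG\to[0,1]$ and numbers $c_g>0$, indexed by $g\in\G\setminus B$, such that:
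\begin{enumerate}
\item $\sum_g\chi_g(y)=1$ for $y\in\G\setminus B$;
\item $\chi_g(gx)>0$ if and only if $u(g,x)>\e/4$ and $gx\notin B$;
\item $\chi_g$ is $Ce^{A|g|}$-Lipschitz, and for $g\notin S$ the function $\chi_g/c_g$ is also $Ce^{A|g|}$-Lipschitz and at most $1$;
\item $\sum_gc_ge^{R|g|}<\infty$ for every $R$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\varphi_g=0$ on $B$, and elsewhere
\[
\varphi_g(y)=\min\{1,\max\{0,\tfrac4\e u(g,g^{-1}y)-1\}\}.
\]
Since $B$ is a finite set of isolated points, $\varphi_g$ is $Ce^{A|g|}$-Lipschitz. List $S$ as $g_1,g_2,\dots$ with $|g_k|$ nondecreasing. Put
\[
\varphi'_{g_k}=\max_{j\le k}\varphi_{g_j}-\max_{j<k}\varphi_{g_j},
\]
where the empty maximum is $0$, and put $\varphi'_g=0$ for $g\notin S$. Then $0\le\varphi_g'\le\varphi_g$, and $\varphi'_g$ is $2Ce^{A|g|}$-Lipschitz. By Lemma \ref{cover}, $\sum\varphi'_g=1$ on $\G\setminus B$. Choose $c_g>0$ satisfying (4) and $\sum c_g\le1$. The functions
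\[
\chi_g=c_g\varphi_g+\Big(1-\sum_hc_h\varphi_h\Big)\varphi_g'
\]
have the required properties.
\end{proof}

\subsection{The Operator and Its Spectrum}

Define
\[
L_tf(x)=\sum_{g\in\G\setminus B}\chi_g(gx)\,e^{-\ip t{\beta(g,x)}}f(gx).
\]
By the gap, there is $s_0>0$ with $Q_S(t_0-s_0\one)<\infty$. Put $\gamma=\min\{1,s_0/(6A)\}$ and $U=\{t\in\mathbb C^m:\|t-t_0\|_\infty<s_0/2\}$.

\begin{lem}\label{hol}
The series defining $L_t$ converges in operator norm on $C^\gamma$, absolutely and uniformly for $t\in U$. In particular $L_t$ is holomorphic in $t$.
\end{lem}

\begin{proof}
Where $\chi_g(gx)\neq0$, we have
\[
e^{-\ip t{\beta(g,x)}}=e^{-\ip t{\k(g)}}\prod_i\max\{u_i(g,x),\e/4\}^{-t_i}.
\]
By (P1), the product is an entire $C^\gamma$-valued function of $t$, bounded uniformly in $g$ and $t\in U$. A $K$-Lipschitz function with values in $[0,1]$ has $[\,\cdot\,]_\gamma\le K^\gamma$, so $\|\chi_g\circ g\|\le Ce^{2A\gamma|g|}$. Composition with $g$ has norm at most $e^{A\gamma|g|}$. The $g$th term therefore has norm at most
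\[
Ce^{-\ip{\operatorname{Re}t}{\k(g)}+3A\gamma|g|}\le Ce^{-\ip{t_0}{\k(g)}+s_0|g|},
\]
with an additional factor $c_g$ if $g\notin S$. These bounds are summable.
\end{proof}

Write $r(L)$ and $r_{\rm ess}(L)$ for the spectral radius and essential spectral radius on $C^\gamma$.

\begin{lem}\label{qc}
For real $t\in U$ we have $r_{\rm ess}(L_t)\le2^{-\gamma}r(L_t)$.
\end{lem}

\begin{proof}
Expanding the $n$th power gives $L_t^nf(x)=\sum_{\mathbf g}p_{\mathbf g}(x)f(x_n)$. Here $\mathbf g$ runs over sequences $(g_1,\dots,g_n)$ in $\G\setminus B$, $x_j=g_j\cdots g_1x$, and $p_{\mathbf g}\ge0$. By Lemma \ref{hol}, $\sum\|p_{\mathbf g}\|<\infty$. If $p_{\mathbf g}(x)>0$ and $\varrho(x,x')\le\e/8$, then \eqref{contr} gives $\varrho(x_n,x_n')\le2^{-n}\varrho(x,x')$. So for such $x,x'$,
\[
|L_t^nf(x)-L_t^nf(x')|\le\Big(2^{-n\gamma}L_t^n1(x)\,[f]_\gamma+\|f\|_\infty\sum_{\mathbf g}[p_{\mathbf g}]_\gamma\Big)\varrho(x,x')^\gamma .
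\]
Pairs at distance more than $\e/8$ are controlled by the supremum norm. Thus
\[
\|L_t^nf\|\le2^{-n\gamma}\|L_t^n1\|_\infty\|f\|+R_n\|f\|_\infty,
\]
and Hennion's theorem applies.
\end{proof}

\begin{lem}\label{spec}
Let $t\in U$ be real. If $t\in\D$, then $r(L_t)<1$. If $t\in\M$, then $r(L_t)=1$ and $1$ belongs to the spectrum of $L_t$.
\end{lem}

\begin{proof}
Let $t\in\D$. Substituting $y=gx$ and using Lemma \ref{pou}(1) gives
\begin{equation}\label{renew}
\int(f-L_tf)\,dm_t=\int_Bf\,dm_t\qquad(f\in C^\gamma).
\end{equation}
If $r(L_t)\ge1$, Lemma \ref{qc} provides an eigenfunction $f\ne0$ with $|f|\le L_t|f|$. By \eqref{renew} applied to $|f|$, we get $f=0$ on $B$ and $L_t|f|=|f|$ on $\G$. Each $y\in\G\setminus B$ is $gx$ with $\chi_g(y)>0$, and then $|x|\le|y|-1$ by \eqref{contr}. If $f(x)=0$, then $L_t|f|(x)=0$, so $f(y)=0$. By induction $f$ vanishes on $\G$, hence on $\bG$. This contradiction shows that $r(L_t)<1$. Taking $f=(1-L_t)^{-1}1$ in \eqref{renew}, we obtain
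\begin{equation}\label{res}
Q(t)=\sum_{y\in B}e^{-\ip t{\k(y)}}\big((1-L_t)^{-1}1\big)(y).
\end{equation}

Now let $t\in\M$. If $r(L_t)>1$, then $L_t$ has an isolated eigenvalue of modulus greater than $1$. It persists for $L_{t+s\one}$ with $s>0$ small, which we have just excluded. If $1-L_t$ were invertible, \eqref{res} would continue $s\mapsto Q(t+s\one)$ holomorphically across $s=0$. This contradicts Landau's theorem that a Dirichlet series with nonnegative coefficients is singular at its abscissa of convergence.
\end{proof}

\begin{lem}\label{simple}
The number $1$ is an algebraically simple isolated eigenvalue of $L=L_{t_0}$, with a strictly positive eigenfunction $h$. The operator $Pf=L(hf)/h$ preserves a probability measure $\nu_0$ whose support contains $\L$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{irr}
\text{for every $x\in\bG$, the closure of $\{gx:\chi_g(gx)>0\}$ contains $\L$.}
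\end{equation}
Let $g_k\to\xi\in\L$, and choose $f_k\in F$ with $u(g_k,f_kx)\ge c$. Then $g_kf_kx\to\xi$ by \eqref{near}. By \eqref{coc} and the choice of $\e$, we have $u(g_kf_k,x)\ge\e$. Lemma \ref{pou}(2) now gives \eqref{irr}.

By Lemmas \ref{qc} and \ref{spec}, $1$ is a pole of the resolvent, say of order $k$. The nonzero operator $\Pi=\lim_{z\downarrow1}(z-1)^k(z-L)^{-1}$ is positive, by the Neumann series. So $h=\Pi1$ is nonnegative and nonzero, and $Lh=h$.

Suppose that $h$ vanishes on $\L$. In the expansion of $L^nh(x)$, each term with $p_{\mathbf g}(x)>0$ has $x_1\notin B$, so $\varrho(x_1,\L)\le\e/8$. Then $\varrho(x_n,\L)\le2^{-n}$ by \eqref{contr} and the invariance of $\L$. Hence $h(x)\le2^{-n\gamma}[h]_\gamma L^n1(x)$. This tends to $0$ because $r(L)=1$, a contradiction. So $h$ is positive somewhere on $\L$, and \eqref{irr} gives $h=Lh>0$ everywhere.

The operator $P$ is positive and $P1=1$. Let $f$ be real with $Pf=f$. Applying \eqref{irr} at a maximum point shows that $f=\max f$ on $\L$. Likewise $f=\min f$ on $\L$, so $f$ is constant. There is no Jordan block, since $\|P^nf\|_\infty\le\|f\|_\infty$. The spectral projection of $P$ at $1$ is positive, so it has the form $f\mapsto\int f\,d\nu_0$ for a $P$-invariant probability measure $\nu_0$. If $f\ge0$ is nonzero somewhere on $\L$, then $Pf>0$ by \eqref{irr}, so $\int f\,d\nu_0>0$.
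\end{proof}

\subsection{Proof of Theorem \ref{crit}}

For $t$ near $t_0$, the spectrum of $L_t$ near $1$ is a single simple eigenvalue $\lambda(t)$. It is holomorphic in $t$, and real for real $t$. By Lemma \ref{spec}, $\lambda=1$ on $\M$ near $t_0$.

Write $Pf(x)=\sum_gq_g(x)f(gx)$, and let $\mathbb E$ denote integration over pairs $(g,x)$ against $q_g(x)\,d\nu_0(x)$. Fix $v\in\R^m$ and put $Z=\ip v{\beta(g,x)}$. For small real $s$ there are real functions $f_s\in C^\gamma$, analytic in $s$, with $f_0=1$ and
\begin{equation}\label{eig}
\sum_gq_g(x)e^{-sZ}f_s(gx)=\lambda(t_0+sv)f_s(x).
\end{equation}
Lemma \ref{hol} allows us to differentiate term by term. Let dots denote derivatives at $s=0$. Differentiating \eqref{eig} and integrating against $\nu_0$ gives $\dot\lambda=-\mathbb EZ$. For $v=\one$ this is negative, by \eqref{contr}. So near $t_0$ the set $\{\lambda=1\}$ is an analytic graph over $\one^\perp$. It contains the continuous graph $\M$, so the two coincide near $t_0$.

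Now let $v$ be tangent to $\M$ at $t_0$, so that $\dot\lambda=0$. The first derivative of \eqref{eig} reads $\sum_gq_g(x)(\dot f(gx)-Z)=\dot f(x)$. Integrating the second derivative and using the invariance of $\nu_0$, we find
\[
\ddot\lambda=\mathbb E\big(Z^2-2Z\dot f(gx)\big)=\mathbb E\big(\dot f(gx)-Z-\dot f(x)\big)^2 .
\]
Suppose that the second fundamental form vanishes on $v$, that is, $\ddot\lambda=0$. By continuity, $Z=\dot f(gx)-\dot f(x)$ whenever $x\in\L$ and $q_g(x)>0$. By (P3), for each $g\notin B$ there is $x\in\L$ with $u(g,x)\ge c$. For this $x$ we have $q_g(x)>0$, and $Z-\ip v{\k(g)}$ is bounded independently of $g$. Hence $v\in V_0$. Conversely, $\M$ is invariant under translation by $V_0$. \qed

\section{The Manhattan Curve}\label{s4}

\subsection{Relatively Anosov Groups}

Here we use a single structure of type (H) and identify $\R^m$ with $\mathfrak a_\theta^*$. As in \cite{CZZ}, $\G$ is \emph{relatively $\theta$-Anosov} if it is hyperbolic relative to a finite collection $\mathcal P$ of subgroups, and $\L_\theta$ is equivariantly homeomorphic to the Bowditch boundary. Passing to a quotient of $G$, we may assume that $P_\theta$ contains no simple factor of $G$. We quote two results of Canary--Zhang--Zimmer \cite[Section 1]{CZZ}.
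\begin{enumerate}
\item[(a)] $\delta^\phi(\G)<\infty$ if and only if $\phi(\mu(g))\to+\infty$ on $\G$. In that case $\phi(\mu(g))\ge C^{-1}|g|-C$ for some $C$.
\item[(b)] If $\delta^\phi(\G)<\infty$, then $\delta^\phi(P)<\delta^\phi(\G)$ for each $P\in\mathcal P$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Dh}]
Let $t\in\M$, with the measure $\nu$ of Lemma \ref{shadow}. We claim that $\ip t{\k(g)}\to+\infty$. If not, there are distinct $g_n$ with $\ip t{\k(g_n)}$ bounded above and $g_n^{\pm1}\to\xi^\pm\in\L$. The sets $O_{g_n}$ shrink to $\xi^+$ by \eqref{near}, and their masses are bounded below. So $\xi^+$ is an atom, as is each point of its orbit. Take distinct $\zeta,\zeta'\in\G\xi^+\setminus\{\xi^-\}$. By (T), $u(g_n,\zeta)$ and $u(g_n,\zeta')$ are bounded below. Hence $g_n\zeta$ and $g_n\zeta'$ tend to $\xi^+$ and have masses bounded below. There are only finitely many such atoms, so $g_n\zeta=\xi^+=g_n\zeta'$ for large $n$. This is absurd, and the claim follows.

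By the claim and (a), $\M=\{\phi:\delta^\phi(\G)=1\}$. By (a) and (b), each $Q_P$ with $P\in\mathcal P$ converges near every point of $\M$.

Let $Y$ be the Groves--Manning cusped graph \cite{GM}. It is hyperbolic, its vertices of depth zero form $\G$, and its boundary is $\L$. Sequences in $\G$ have the same limits in $Y\cup\L$ as in $\bG$, because in both cases the limit is the attracting point for the convergence action on $\L$. Let $e=y_0,\dots,y_n=y$ be the vertices of depth zero on a geodesic from $e$ to $y$. Each $y_{j-1}^{-1}y_j$ lies in the union $\Sigma$ of a finite generating set and the groups $P\in\mathcal P$. The points $y_j^{-1}$ and $y_j^{-1}y$ have Gromov product $0$ at $e$, so sequences of such pairs never converge to a common boundary point. By (T) and compactness, there is $\e>0$ with $u(y_j,y_j^{-1}y)\ge\e$ for all $y$ and $j$.

Let $B\ni e$ be finite and let $y\in I(\e,B)$, $y\neq e$. Each $y_j$ lies in $B$ or in $yB^{-1}$. So for some $j$ we have $y_{j-1}\in B$ and $y_j\in yB^{-1}$, that is, $y\in B\Sigma B$. Thus every point of $\M$ has a gap at infinity, and Theorem \ref{crit} shows that $\M$ is analytic.

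Suppose that $\G$ is Zariski dense. Its limit cone has nonempty interior \cite{Ben}, so $V_0=0$ and the second fundamental form is definite. By Quint's duality \cite{Qui1,KOW}, the growth indicator $\psi$ is concave and homogeneous, and $\overline\D=\{\phi:\phi\ge\psi\}$. So for $v$ in the interior of the limit cone, $\psi(v)=\min_{\phi\in\overline\D}\phi(v)$. The minimum is attained at the point $\phi_v\in\M$ with inward normal $v$. Definiteness makes the Gauss map of $\M$ a local analytic diffeomorphism. Hence $v\mapsto\phi_v=d\psi_v$ is analytic, and the kernel of its differential is $\R v$. The assertions on $\psi$ follow.
\end{proof}

\subsection{Geometrically Finite Groups}

We return to the pair $\rho_1,\rho_2$, with $\k=\frac12(d_1,d_2)$ and $t=(2a,2b)$. We write $Q_T(a,b)$ and regard $\D$ as a subset of the $(a,b)$-plane. We omit $\rho_i$ when $\G$ acts on $\H^{n_i}$.

\begin{lem}\label{axis}
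For any discrete faithful $\rho_1,\rho_2$:
\begin{enumerate}
\item $\overline\D\cap\{b=0\}=[\delta_1,\infty)\times\{0\}$;
\item if $\rho_1(P)$ is a parabolic subgroup, then $Q_P$ is finite on $\C$.
\end{enumerate}
\end{lem}

\begin{proof}
A point of $O_g$ determines a geodesic segment or ray from $o_1$ passing within a fixed distance $r_0$ of $go_1$. So on $\C$, Lemma \ref{shadow} gives $Q_T\le CM(T)$, where $M(T)$ is the largest number of $g\in T$ with $go_1$ within $r_0$ of a single ray from $o_1$.

For the annuli $T=\{k\le d_1<k+1\}$, $M(T)$ is bounded uniformly in $k$. So $(a,0)\in\C$ forces $a\ge\delta_1$, and (1) follows. The orbit $Po_1$ lies on a horosphere. A geodesic meets the $r_0$-neighborhood of a horosphere in at most two segments of bounded length. So $M(P)<\infty$, which gives (2).
\end{proof}

From now until the end of Section \ref{ss:main}, $\rho_1$ is geometrically finite. Passing to a subgroup of finite index changes neither $\C$ nor the statement of Theorem \ref{A}. By Selberg's lemma we may therefore assume that $\G$ is torsion-free. Let $\mathcal P$ be a finite set of representatives for the conjugacy classes of maximal parabolic subgroups of $\rho_1$.

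Take $o_1$ in the convex hull of the limit set. There is an invariant family of disjoint open horoballs at the parabolic points, missing $o_1$, such that $\G$ acts cocompactly on the hull minus the horoballs \cite{Bow}. Each cusp group acts cocompactly on the part of its horosphere lying in the hull.

Given $y\in\G\setminus\{e\}$, we mark points $o_1=z_0,\dots,z_n=yo_1$ on $[o_1,yo_1]$. The point $z_j$ is the first point after $z_{j-1}$ that is at distance at least $1$ from it and outside the horoballs, or $yo_1$ if there is none. Put $\tau_j=d(z_{j-1},z_j)$, so that $\tau_j\ge1$ for $j<n$. Choose $e=y_0,\dots,y_n=y$ with $d(y_jo_1,z_j)\le D$, where $D$ is a constant, and put $s_j=y_{j-1}^{-1}y_j$.

If $\tau_j>1$, the geodesic enters a horoball within distance $1$ of $z_{j-1}$ and leaves it at $z_j$. Let $g_jP_jg_j^{-1}$, with $P_j\in\mathcal P$, be the stabilizer of this horoball. Then $y_{j-1},y_j\in g_jP_jF_0$ for a fixed finite set $F_0$, and different $j$ give different horoballs. So all $s_j$ lie in a fixed set $\Sigma$, the union of a finite set and the sets $F_0^{-1}PF_0$, $P\in\mathcal P$.

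We follow this itinerary in the second space, by putting $\s_j=[y_{j-1}o_2,y_jo_2]$. For geodesic segments $\s,\ell$ in $\H^{n_2}$, let $\pi_\ell$ be the nearest point projection to $\ell$, and let $|\s|_\ell$ be the length of $\pi_\ell(\s)$. The map $\pi_\ell$ is $1$-Lipschitz. It contracts paths at distance at least $r$ from $\ell$ by a factor of at least $\cosh r$. There is a universal $c_0$ such that, if $|\s|_\ell>c_0$, then $\pi_\ell(\s)$ lies in the $c_0$-neighborhood of $\s$.

\begin{lem}\label{overlap}
There are constants $D_1$ and $N(r)$, independent of $y$, such that:
\begin{enumerate}
\item $|\s_k|_{\s_j}\le D_1$ whenever $j\ne k$;
\item for each $j$, at most $N(r)$ indices $k$ satisfy $d(y_ko_2,\s_j)\le r$.
\end{enumerate}
\end{lem}

The proof is in the appendix. The next proposition is the main geometric step. Its idea is that a stretch of the itinerary which stays far from $[o_2,yo_2]$ is much longer for $d_1$ than for $d_2$, and so carries little weight when $a>0$.

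\begin{prop}\label{gap}
If a point of $\C$ has $a>0$ and $Q_\Sigma$ converges near it, then it has a gap at infinity.
\end{prop}

\begin{proof}
Work in a compact neighborhood of the point on which $Q_\Sigma$ is bounded, $a\ge a_0>0$ and $|b|\le b_0$. Fix $\omega>\delta_2$, and $\alpha\in(0,1]$ with $3\alpha(b_0+\omega)\le a_0/2$. Put $D_2=2(D_1+4c_0)$.

\smallskip
\emph{Step 1: distant steps have small projection.} There is $K_0$ such that, for every segment $\ell$ and every $i<n$,
\begin{equation}\label{small}
|\s_i|_\ell\le D_2\ \text{ and }\ d(y_io_2,\ell)\ge K_0\quad\Longrightarrow\quad|\s_i|_\ell\le\alpha\tau_i .
\end{equation}
This is clear if $\tau_i\ge D_2/\alpha$. Otherwise $s_i$ lies in a fixed finite set, so $\s_i$ has length at most some $M$. Then $|\s_i|_\ell\le M/\cosh(K_0-M)\le\alpha$ for large $K_0$.

Let $K\ge\max\{K_0,D\}$ and $\e=e^{-K}$. Let $B$ be finite and $y\in I(\e,B)\setminus\{e\}$. Below, $C$ denotes constants independent of $y,K,B$, while $C'$ may depend on $K$ and $B$ but not on $y$. Put $\ell=[o_2,yo_2]$ and $r_j=d(y_jo_2,\ell)$. We have $u_1(y_j,y_j^{-1}y)\ge e^{-D}$ and $u_2(y_j,y_j^{-1}y)\ge e^{-r_j}$. So $r_j>K$ unless $y_j\in B$ or $y_j^{-1}y\in B$. That is, $r_j>K$ for all but $C'$ indices.

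Let $J=\{j_1<\dots<j_q\}$ be the set of $j$ with $|\s_j|_\ell>D_2$. Group the remaining letters into consecutive, possibly empty, blocks:
\[
y=w_0s_{j_1}w_1\cdots s_{j_q}w_q .
\]
Let $\tau(w)$ be the sum of the $\tau_i$ over a block $w$, and put $T=\sum_{i\notin J}\tau_i$. By \eqref{small},
\begin{equation}\label{e1}
\sum_{i\notin J}|\s_i|_\ell\le\alpha T+C'.
\end{equation}

\smallskip
\emph{Step 2: the ends of the blocks.} Let $w$ be a block adjacent to $s_j$, where $j\in J$. Let $x\in\H^{n_2}$ be their common vertex, and let $x'$ be the other end of $w$. We claim that $d(x,\ell)\le\alpha\tau(w)+C$.

Write $\pi=\pi_{\s_j}$. By Lemma \ref{overlap}, the implication \eqref{small} for the segment $\s_j$ applies to all but $N(K_0)+1$ letters of $w$, and each exception contributes at most $D_1$. Hence $d(x,\pi x')\le\alpha\tau(w)+C$.

The point $x'$ is an endpoint either of $\ell$ or of some $\s_k$ with $k\in J\setminus\{j\}$. Such a $\s_k$ passes within $c_0$ of $\ell$. In both cases, some $z\in\ell$ satisfies $d(\pi x',\pi z)\le D_1+c_0$. Finally take $z'\in\ell$ within $c_0$ of $\s_j$. Either $d(\pi z,\pi z')\le c_0$, or $[z,z']\subset\ell$ passes within $c_0$ of $\pi z$. So $d(\pi z,\ell)\le2c_0$, and the claim follows.

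Summing over $J$ gives
\begin{equation}\label{e2}
\sum_{j\in J}(r_{j-1}+r_j)\le2\alpha T+Cq .
\end{equation}
The left side is at least $2Kq-C'$, so
\begin{equation}\label{e3}
T\ge(K-C)q-C'.
\end{equation}
The distance between the ends of a block is at most the sum of their distances to $\ell$ and the projections of its letters. So \eqref{e1} and \eqref{e2} give
\begin{equation}\label{e4}
\sum_{k=0}^qd_2(w_k)\le3\alpha T+Cq+C'.
\end{equation}

\smallskip
\emph{Step 3: the lengths of $y$.} For distinct $j,k\in J$, every point of $\pi_\ell(\s_j)\cap\pi_\ell(\s_k)$ is within $c_0$ of both $\s_j$ and $\s_k$. By Lemma \ref{overlap}(1), this intersection has length at most $D_1+4c_0=D_2/2$. The intervals $\pi_\ell(\s_j)$, $j\in J$, are longer than $D_2$. They therefore have disjoint interiors once $D_2/2$ is removed from each end. Using \eqref{e2},
\[
d_2(y)\ge\sum_{j\in J}|\s_j|_\ell-D_2q\ge\sum_{j\in J}d_2(s_j)-2\alpha T-Cq .
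\]
The triangle inequality and \eqref{e4} give an upper bound. Since also $d_1(y)=\sum_i\tau_i$, we obtain
\[
\Big|d_2(y)-\sum_{j\in J}d_2(s_j)\Big|\le3\alpha T+Cq+C',\qquad\Big|d_1(y)-T-\sum_{j\in J}d_1(s_j)\Big|\le2Dq .
\]

\smallskip
\emph{Step 4: summation.} We have $(a_0-3\alpha b_0)T\ge3\alpha\omega T+\frac{a_0}2T$. Combining Step 3 with \eqref{e3} and \eqref{e4},
\[
ad_1(y)+bd_2(y)\ge\sum_{j\in J}\big(ad_1(s_j)+bd_2(s_j)\big)+\omega\sum_{k=0}^qd_2(w_k)+\Big(\frac{a_0K}2-C\Big)q-C'.
\]
The element $y$ is determined by the $w_k\in\G$ and the $s_{j_k}\in\Sigma$. With $W=\sum_{g\in\G}e^{-\omega d_2(g)}<\infty$, it follows that
\[
Q_{I(\e,B)}(a,b)\le1+e^{C'}W\sum_{q\ge0}\big(e^{C-a_0K/2}\,W\,Q_\Sigma(a,b)\big)^q .
\]
This converges once $K$ is large, and the choice of $K$ does not depend on $B$.
\end{proof}

\subsection{Proof of the Main Results}\label{ss:main}

\begin{proof}[Proof of Theorem \ref{A}]
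Let $(a,b)\in\C$ with $a>0$, and assume that $b>0$ if $\rho_2$ opens a cusp. We check that $Q_P$ converges near $(a,b)$ for each $P\in\mathcal P$. The group $P$ is virtually $\mathbb Z^k$, and $d_1(p)=2\log\|p\|+O(1)$ for $p\ne e$, where $\|\cdot\|$ is a word length on $P$. The group $\rho_2(P)$ is elementary, so it is either parabolic or generated by a loxodromic element.

In the first case also $d_2(p)=2\log\|p\|+O(1)$. So $Q_P$ converges exactly on the open half-plane $a+b>k/2$. This half-plane contains $\C$, by Lemma \ref{axis}(2). In the second case $d_2(p)$ grows linearly in $\|p\|$. So $Q_P$ converges when $b>0$ and diverges when $b<0$.

Hence $Q_\Sigma$ converges near $(a,b)$. Proposition \ref{gap} and Theorem \ref{crit} give analyticity at $(a,b)$. They also give (3), since $V_0\ne0$ exactly when some $d_2-cd_1$ with $c>0$ is bounded.

If a cusp is opened, we have just seen that $\D\subset\{b\ge0\}$. By Lemma \ref{axis}(1), $\C\cap\{b\le0\}=[\delta_1,\infty)\times\{0\}$. An analytic arc through $(\delta_1,0)$ containing part of this ray would lie in the axis near that point, and $\C$ does not.
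\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
By Lemma \ref{axis}(1), $\C$ contains $(\delta_1,0)$ and $(0,\delta_2)$, and each of its points has $a>0$ or $b>0$. Apply Theorem \ref{A} to $(\rho_1,\rho_2)$ and to $(\rho_2,\rho_1)$. If two Fuchsian representations are not conjugate in $\mathrm{Isom}(\H^2)$, their product is Zariski dense in $\mathrm{PSL}(2,\R)^2$ by Goursat's lemma. Its limit cone then has nonempty interior \cite{Ben}, so no $d_2-cd_1$ is bounded.
\end{proof}

\subsection{Counterexamples}

The construction is in the spirit of the exotic Schottky groups of \cite{DOP}.

\begin{proof}[Proof of Theorem \ref{Cx}]
We need two torsion-free discrete groups $H,E<\mathrm{Isom}(\H^n)$ with nonempty domains of discontinuity. The Poincar\'e series of $H$ should converge at its critical exponent $\delta>0$. The group $E$ should be a Schottky group with critical exponent greater than $\delta$.

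For $n=2$, take any Schottky group $E$, and let $H$ be the commutator subgroup of a rank three Schottky group of smaller exponent. By Rees \cite{Ree}, a normal subgroup of a Schottky group with quotient $\mathbb Z^3$ has the same exponent and is of convergence type.

For the finitely generated example, let $H$ be a singly degenerate surface group acting on $\H^3\subset\H^n$. Its exponent is $2$ by \cite{BJ}. Its series converges at $2$ because its domain of discontinuity in $\partial\H^3$ is nonempty. Let $E$ be generated by translations of length $2$ along $n$ orthogonal axes through a point. This is a Schottky group because $\sinh1>1$. Its exponent is at least $\frac12\log(2n-1)$, which exceeds $2$ for large $n$.

Each of $H$ and $E$ has a half-space disjoint from all its nontrivial translates. Conjugate the groups so that the complementary half-spaces $U_H,U_E$ have disjoint closures in $\H^n\cup\partial\H^n$, and take a base point $o$ outside both. By ping-pong, we obtain a discrete faithful representation $\rho_1$ of $\G=H*E$. Let $\rho_2=\rho_1\circ\iota$, where $\iota$ is the identity on $H$ and raises each free generator of $E$ to the $k$th power. Gromov products at $o$ between points of $U_H$ and $U_E$ are bounded. So every alternating product of nontrivial elements of $H$ and $E$ satisfies
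\[
d_i(g_1\cdots g_l)\ge\sum_jd_i(g_j)-Cl\qquad(i=1,2),
\]
with $C$ independent of $k$.

Consider the segment $a+b=\delta$, $\delta/2\le b\le\delta$. On it, $Q_{H\setminus\{e\}}$ is finite and independent of $k$. On the other hand
\[
Q_{E\setminus\{e\}}(a,b)\le\sum_{g\in E\setminus\{e\}}e^{-\delta d_2(g)/2}\longrightarrow0\quad\text{as }k\to\infty,
\]
because $E$ is convex cocompact. For large $k$, comparison with a geometric series shows that $Q$ is finite on the segment. Since $Q\ge Q_H=\infty$ when $a+b<\delta$, the segment lies in $\C$.

The part of $\C$ in the open positive quadrant is an arc. If it were analytic, it would be the whole open segment of the line $a+b=\delta$, and so $(\delta,0)\in\C$. This contradicts Lemma \ref{axis}(1), because $\delta_1>\delta$.
\end{proof}

\section{Appendix}

\subsection*{The Proof of Lemma \ref{overlap}}

If $\tau_j\le1$, then $\s_j$ has bounded length, so (1) holds for every pair involving $j$. In this case $d(y_ko_2,\s_j)\le r$ confines $y_j^{-1}y_k$ to a finite set. This bounds $d(z_j,z_k)$ and gives (2).

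If $\tau_j>1$, the endpoints of $\s_j$ are at bounded distance from those of a segment $\s_j'=g_j[po_2,p'o_2]$ with $p,p'\in P_j$. Moving endpoints a bounded distance changes lengths of projections by a bounded amount, so we may replace $\s_j$ by $\s'_j$. There are two types.

\emph{Loxodromic type.} If $\rho_2(P_j)$ is loxodromic, then $\s_j'$ stays at bounded distance from the orbit $g_jP_jo_2$ and from the axis of $g_jP_jg_j^{-1}$.

\emph{Parabolic type.} If $\rho_2(P_j)$ is parabolic, place its fixed point at $\infty$ in the upper half-space. Fix an element $p_j\ne e$ of an abelian subgroup of finite index in $P_j$, depending only on the group $P_j\in\mathcal P$. The Euclidean displacement of $p_j$ takes finitely many values on $P_jo_2$. It is convex and independent of height, so it is uniformly bounded on the segments $[po_2,p'o_2]$. The hyperbolic displacement there is thus $O(1/\text{height})$. Hence:

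\smallskip
$(*)$ For each $\varepsilon>0$ there is $R$ such that $g_jp_jg_j^{-1}$ moves by less than $\varepsilon$ every point of $\s_j'$ at distance at least $R$ from both endpoints.

\smallskip
On the other hand, $\rho_2(\G)$ is discrete and torsion-free. Hence:

\smallskip
$(**)$ For each $r$ there is $\varepsilon(r)>0$ such that every nontrivial element moves every point within $r$ of $\G o_2$ by at least $\varepsilon(r)$.

\smallskip
We prove (2). Suppose $d(y_ko_2,\s_j')\le r$. Then $y_ko_2$ is at a distance from $g_jP_jo_2$ that is bounded in terms of $r$. This is clear in the loxodromic type, and follows from $(*)$ and $(**)$ in the parabolic type. So $y_k\in g_jP_jF(r)$ for a finite set $F(r)$. Hence $z_k$ lies in a bounded neighborhood of the corresponding horosphere in $\H^{n_1}$. A geodesic meets such a neighborhood in at most two segments of bounded length, which bounds the number of indices $k$.

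We prove (1). Let $j\neq k$ with $\tau_j,\tau_k>1$. The groups $g_jP_jg_j^{-1}$ and $g_kP_kg_k^{-1}$ have different fixed points in $\partial\H^{n_1}$. So no nontrivial element of the first generates a virtually nilpotent group with a nontrivial element of the second.

If both segments are of loxodromic type, the two axes are therefore distinct. They are lifts of a fixed finite set of closed geodesics in $\rho_2(\G)\backslash\H^{n_2}$, so their mutual projections have bounded length.

In the remaining cases, suppose that $|\s'_k|_{\s'_j}$ is very large. Then some point of $\s_j'$ far from its endpoints is very close to a point of $\s_k'$ far from its endpoints. If the types differ, this contradicts $(*)$ and $(**)$. If both are parabolic, then by $(*)$ the elements $g_jp_jg_j^{-1}$ and $g_kp_kg_k^{-1}$ move a common point by less than the Margulis constant of $\H^{n_2}$. They then generate a virtually nilpotent group, which is again a contradiction. \qed

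\end{document}
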